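\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\gw}[2]{\left\langle\!\left\langle\, #2 \,\right\rangle\!\right\rangle_{#1}}
\newcommand{\vw}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}
\allowdisplaybreaks

\title{Topological Recursion Relations in All Genera\\ and Semisimple Reconstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
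\maketitle

\begin{abstract}
We give a closed formula, valid in every genus $g$, for a topological recursion relation for each degree-$g$ monomial in the $\psi$ classes. We then prove the conjecture that universal equations determine the Gromov-Witten invariants of all genera from those of genus 0 when quantum cohomology is semisimple. The same argument establishes the Givental-Teleman formula in the Chow ring for homogeneous semisimple theories. In particular, Witten's $r$-spin class is tautological as an algebraic cycle.
\end{abstract}

A linear relation among strata of $\M_{g,n}$ decorated with $\psi$ classes gives a differential equation for the Gromov-Witten potentials $F_0,\ldots,F_g$ of every compact symplectic manifold. These are the {\it universal equations}. Those which express a monomial in the $\psi$ classes by boundary terms are called {\it topological recursion relations}. Explicit equations of genus 1 and 2 are in \cite{Ge1}, \cite{Ge2}, \cite{BP}. Kimura and Liu found the relation for $\psi_1^3$ on $\M_{3,1}$ in \cite{KL1} and treated $\M_{3,2}$ in \cite{KL2}, and Wang \cite{W} treated genus 4. In arbitrary genus, there are explicit relations for $\psi_1^k$ with $k\geq 2g$ \cite{LP}. Relations of the lowest possible degree $g$ exist by \cite{CJWZ} and \cite{KLLS}, where they are obtained by solving triangular systems. Janda and Wang \cite{JW} recently computed some of their coefficients, and noted that complete formulas were known only for $g\leq4$.

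The motivation stated in \cite{KL1} was the conjecture that universal equations determine all $F_g$ from $F_0$ if the quantum cohomology is semisimple (see also \cite{L2}). This was proved in genus 1 in \cite{DZ} and in genus 2 in \cite{L3}. It is recorded as open in \cite{CJWZ} and \cite{JW}. The purpose of this paper is to give the topological recursion relations in closed form for all $g$ and $n$, and to prove this conjecture.

We need some notation. Let $\Gamma$ be a stable graph with vertex set $V(\Gamma)$, edge set $E(\Gamma)$ and gluing map $\xi_\Gamma$. Let $v_i$ be the vertex carrying the $i$-th leg, and put $\chi_v=2g(v)-2+n(v)$, where $n(v)$ is the valence. For integers $k_i\geq0$ and $m_e\geq1$, set
\[ [\Gamma,k,m]=\xi_{\Gamma*}\Big(\prod_i\psi_i^{k_i}\prod_{e\in E(\Gamma)}(\psi_e'+\psi_e'')^{m_e-1}\Big), \]
where $\psi_e',\psi_e''$ are the $\psi$ classes at the two branches of the node $e$. Orient each edge $e$ from $e_-$ to $e_+$ and assign a variable $z_e$ to it. A spanning tree $\cT$ determines linear functions $y_v$ of $z$, up to a common summand, by the equations $y_{e_+}-y_{e_-}=z_e$ for $e\in\cT$. For a polynomial $f$ in the $y_v$ which is invariant under simultaneous translation, define
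\[ \langle f\rangle_\Gamma=\sum_{\cT}f(y)\prod_{e\notin\cT}\frac{z_e}{z_e-y_{e_+}+y_{e_-}}. \]
This is a polynomial in $z$ (Lemma \ref{lem:flow}). For a polynomial $\Psi(x_1,\ldots,x_n)$, put
\[ Z_\Gamma[\Psi]=\Big\langle\Res_u\frac{\Psi(u+y_{v_1},\ldots,u+y_{v_n})}{\prod_v(u+y_v)^{\chi_v}}\Big\rangle_\Gamma, \]
where $\Res_u$ is the coefficient of $u^{-1}$ in the expansion at $u=\infty$. Finally, let
\begin{align*}
h_p(s_1,\ldots,s_n)&=\sum_{j_1+\cdots+j_n=p}\ \prod_{i=1}^n\frac{s_i^{j_i}}{(2j_i+1)!},\\
\Psi_s(x)&=x_1\cdots x_n\int_0^{x_1^2}h_{2g-1}\big(s_1(x_1^2-y),\ldots,s_n(x_n^2-y)\big)\,dy.
\end{align*}
We use multi-index notation, and $\pi$ denotes the map forgetting the last marked point. Our first main result is the following.

\begin{thm}\label{thm:TRR}
For all $g,n\geq1$ and all $s\in\mathbb Q^n$, the relation
\begin{equation}\label{eqn:TRR}
h_{g-1}(s)\Big(\sum_{i=1}^ns_i\psi_i\Big)^g=\frac{g!}{4}\sum_{\Gamma}\ \sum_{|k|+|m|=g+1}\frac{(-1)^{|E(\Gamma)|-1}}{|\Aut\Gamma|\,k!\,m!}\ \partial_z^{2m}Z_\Gamma\big[\partial_x^{2k}\Psi_s\big]\ \pi_*[\Gamma,k,m]
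\end{equation}
holds in the Chow ring of $\M_{g,n}$. Here $\Gamma$ runs over the stable graphs of genus $g$ with $n+1$ legs which still have an edge after removing the last leg and stabilizing, and $k=(k_1,\ldots,k_n)$. Hence the corresponding universal equation holds for every compact symplectic manifold.
\end{thm}

The factor $\partial_z^{2m}Z_\Gamma[\partial_x^{2k}\Psi_s]$ is a rational number. The push-forward $\pi_*[\Gamma,k,m]$ is given by the string equation, so it is a boundary class without $\kappa$ classes. Since $h_{g-1}(s)>0$ for nonzero $s\in\mathbb Z_{\geq0}^n$, each monomial of degree $g$ is obtained from \eqref{eqn:TRR} by the polarization identity
\begin{equation}\label{eqn:polar}
\psi_1^{l_1}\cdots\psi_n^{l_n}=\frac1{g!}\sum_{0\leq s\leq l,\ s\neq0}(-1)^{g-|s|}\prod_i\binom{l_i}{s_i}\Big(\sum_is_i\psi_i\Big)^g.
\end{equation}
For $n=1$ we have $\Psi_1=2x^{4g+1}/(4g)!$. In the notation recalled in Section \ref{sec:pre}, the extension of the main theorem of \cite{KL1} to all genera is therefore
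\[ \gw{g}{T^g(\vw)}=\frac{g!\,(2g-1)!}{2\,(4g)!}\sum_{\Gamma}\sum_{k+|m|=g+1}\frac{(-1)^{|E(\Gamma)|-1}}{|\Aut\Gamma|\,k!\,m!}\,\partial_z^{2m}Z_\Gamma\big[\partial_x^{2k}x^{4g+1}\big]\gw{}{\pi_*[\Gamma,k,m];\vw}. \]

Our second main result is the reconstruction conjecture.

\begin{thm}\label{thm:recon}
Let $M$ be a compact symplectic manifold with semisimple quantum cohomology, and let $g\geq1$. Given $F_0,\ldots,F_{g-1}$, the potential $F_g$ is the only formal power series which satisfies the genus-$g$ universal equations and the string, dilaton and homogeneity equations, up to an additive constant when $g=1$. Consequently, these equations determine the potentials of all genera from $F_0$, apart from the constant term of $F_1$.
\end{thm}

The homogeneity equation, which is also used in \cite{DZ} and \cite{L3}, cannot be omitted (Remark \ref{rem:hom}). That $F_0$ determines $F_g$ in the semisimple case was conjectured by Givental \cite{Gi} and proved by Teleman \cite{Te} by topological methods. Teleman's theorem concerns cohomological field theories, and a solution of the universal equations is not known in advance to come from such a theory. Our proof does not use that theorem. It is algebraic, and so it has a by-product in the Chow ring.

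\begin{thm}\label{thm:chow}
A homogeneous semisimple Chow field theory with unit is determined by its genus-0 part, and it is given by Givental's graph sum in the Chow ring. In particular, it takes values in the tautological ring.
\end{thm}

This answers the question in \cite[Section 1]{P} for homogeneous theories. We do not settle that question for theories without an Euler field.

To prove Theorem \ref{thm:TRR} we follow \cite{CJWZ} in multiplying Pixton's double ramification relations by $\psi$ classes and pushing forward. The resulting dilaton factors were arranged into a graph sum in \cite{JW}. We evaluate the graph weights by Zagier's spanning tree formula \cite{Pi}, sum the dilaton factors into a residue, and choose $\Psi_s$ so that no linear system is left to solve. The use of polynomials which are odd in each variable was suggested by the half-spin relations of \cite{KLLS}. Theorems \ref{thm:recon} and \ref{thm:chow} rest on a relation on $\M_{g,3g+3}$, given in Section \ref{sec:taut}. It is a tautological form of the nilpotence theorem of Voevodsky \cite{Voe} and Voisin \cite{Voi}, and our use of it is modelled on the contractibility of the Ran space \cite{BD}.

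\section{Preliminaries}\label{sec:pre}

Chow rings have rational coefficients. A {\it decorated graph} is a stable graph $\Gamma$ together with a monomial in the $\psi$ classes of its legs and half-edges. Its class is the push-forward of this monomial under $\xi_\Gamma$. Let $\cR_{g,n}\subset A^*(\M_{g,n})$ be the span of these classes, and let $\cJ_{g,n}$ be the span of those whose graph has no vertex of genus $g$. By the standard rules \cite[Appendix A]{GP}, the $\cR_{g,n}$ are subrings preserved by pull-back under forgetful and gluing maps, and the $\cJ_{g,n}$ are graded ideals preserved by $\pi^*$. Also $\cR_{0,n}=A^*(\M_{0,n})=H^*(\M_{0,n})$.

Suppose that the last leg of a decorated graph $\beta$ is at the vertex $v$ and carries $\psi^0$ or $\psi^1$. Then $\pi_*\beta$ lies in $\cR_{g,n}$. If $v$ is trivalent of genus 0, it is contracted, and the class is zero if $v$ carries a $\psi$ class. Otherwise the leg is removed. For $\psi^0$ one then sums over all ways of lowering one exponent at $v$ by one (string equation). For $\psi^1$ one multiplies by $\chi_v-1$ (dilaton equation).

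We recall Pixton's relations. Let $a\in\mathbb Z^N$ have sum zero, and let $\Gamma$ be an oriented stable graph with $N$ legs. Let $a_v$ be the sum of the $a_i$ at $v$. For $w\in\mathbb R^{E(\Gamma)}$, put $(\partial w)_v=\sum_{e_+=v}w_e-\sum_{e_-=v}w_e$. Let $W_r$ be the set of $w\in\{0,\ldots,r-1\}^{E(\Gamma)}$ with $(\partial w)_v\equiv a_v \pmod r$ for all $v$. The class
\begin{equation}\label{eqn:Pixton}
\sum_\Gamma\frac{r^{-h^1(\Gamma)}}{|\Aut\Gamma|}\sum_{w\in W_r}\xi_{\Gamma*}\Big(\prod_i\exp\big(\tfrac12a_i^2\psi_i\big)\prod_e\frac{1-\exp\big(-\frac12w_e(r-w_e)(\psi_e'+\psi_e'')\big)}{\psi_e'+\psi_e''}\Big)
\end{equation}
is a polynomial in $r$ for large $r$ \cite{JPPZ}. Let $P_g(a)\in A^*(\M_{g,N})$ be its constant term.

\begin{thm}[Clader-Janda \cite{CJ}]\label{thm:CJ}
The class $P_g(a)$ vanishes in all degrees greater than $g$.
\end{thm}

Now let $M$ be a compact symplectic manifold of dimension $2d$. We assume that $M$ has no odd cohomology. For Theorem \ref{thm:TRR} this only saves signs. For Theorem \ref{thm:recon} it is automatic, since odd classes are nilpotent. Choose a basis $\gamma_\alpha\in H^{2q_\alpha}(M;\mathbb C)$ with $\gamma_0=1$, and let $\gamma^\alpha$ be the dual basis for the intersection form $\eta$. Repeated Greek indices are summed. The {\it big phase space} has coordinates $t_m^\alpha$, $m\geq0$, and coordinate vector fields $\tau_m(\gamma_\alpha)$. We write $\gamma_\alpha$ for $\tau_0(\gamma_\alpha)$ and set $\tau_{-1}=0$. The {\it small phase space} is the locus where $t_m^\alpha=0$ for all $m>0$.

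The potential $F_g$ is a power series in the $t_m^\alpha$ over the Novikov ring $\Lambda$. We index degrees by $H_2(M;\mathbb Z)$ modulo torsion, so that $\Lambda$ is a domain. The $n$-th covariant derivative of $F_g$ for the trivial connection $\nabla$ is written $\gw{g}{\vw_1\cdots\vw_n}$. Let $\tau_\pm$ be the operators which shift $m$ by $\pm1$. Following \cite{L1}, put
\[ \vw_1\circ\vw_2=\gw{0}{\vw_1\vw_2\gamma^\alpha}\gamma_\alpha,\qquad T(\vw)=\tau_+(\vw)-\gw{0}{\vw\gamma^\alpha}\gamma_\alpha. \]
Then
\begin{equation}\label{eqn:T}
\vw_1\circ T(\vw_2)=0,\qquad\nabla_{\vw_1}T(\vw_2)=T(\nabla_{\vw_1}\vw_2)-\vw_1\circ\vw_2.
\end{equation}

For a decorated graph $\beta$, define $\gw{}{\beta;\vw_1,\ldots,\vw_n}$ as follows. Place $\vw_i$ on the $i$-th leg and $\gamma_\alpha\otimes\gamma^\alpha$ on each edge. Apply $T^k$ wherever $\psi^k$ occurs, and multiply the tensors $\gw{g(v)}{\cdots}$ of the vertices. The {\it genus-$g$ universal equations} say that this expression, extended linearly, depends only on the class of $\beta$ in $\cR_{g,n}$, for each $n\geq1$. They hold for the Gromov-Witten potentials (cf.\ \cite{Ge2}, \cite{L1}).

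The string, dilaton and homogeneity equations are
\begin{align*}
\mathcal SF_g&=\tfrac12\delta_{g,0}\,\eta(t_0,t_0),& \mathcal S&=\gamma_0-\textstyle\sum_m t_m^\alpha\tau_{m-1}(\gamma_\alpha),\\
\mathcal DF_g&=(2g-2)F_g+\tfrac1{24}\delta_{g,1}\,\chi(M),& \mathcal D&=\tau_1(\gamma_0)-\textstyle\sum_m t_m^\alpha\tau_m(\gamma_\alpha),
\end{align*}
and
\begin{align*}
\cX F_g&=(3-d)(1-g)F_g+\tfrac12\delta_{g,0}\,\eta(c_1\cup t_0,t_0)-\tfrac1{24}\delta_{g,1}\textstyle\int_Mc_1c_{d-1},\\
\cX&=c_1+\textstyle\sum_m(1-m-q_\alpha)t_m^\alpha\tau_m(\gamma_\alpha)-\sum_m t_m^\alpha\tau_{m-1}(c_1\cup\gamma_\alpha).
\end{align*}
Here $t_0=t_0^\alpha\gamma_\alpha$ and $c_i=c_i(M)$. The homogeneity equation combines the dimension constraint with the divisor equation. Let $K$ be an algebraic closure of the fraction field of $\Lambda[[t_0^\alpha]]$. The quantum cohomology is {\it semisimple} if $H^*(M;\mathbb C)\otimes K$, with the product $\circ$ restricted to the small phase space, has a basis of orthogonal idempotents.

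\section{Proof of the genus-$g$ topological recursion relation}

\subsection{Relations obtained from the double ramification cycle}

The following lemma is the top degree part of Zagier's formula \cite[Theorem 3]{Pi}. We include a proof.

\begin{lem}\label{lem:flow}
Let $\Gamma$ be a connected oriented graph, let $(a_v)$ be integers with sum zero, and let $j\in\mathbb Z_{\geq0}^{E(\Gamma)}$. For large $r$, the sum $r^{-h^1(\Gamma)}\sum_{w\in W_r}w^j$ is a polynomial in $r$. Its constant term is a polynomial in $a$ of degree at most $|j|$, whose part of degree $|j|$ is
\[ \partial_z^j\Big\langle\frac{(\sum_va_vy_v)^{|j|}}{|j|!}\Big\rangle_\Gamma. \]
Moreover, $\langle f\rangle_\Gamma$ is a polynomial in $z$ for every translation invariant polynomial $f$.
\end{lem}

\begin{proof}
Let $\varepsilon_e$ take the values $3^{-1},3^{-2},\ldots$ on the edges, so that no nonempty signed sum of distinct $\varepsilon_e$ is an integer. The set $W_r$ consists of the lattice points of the disjoint polytopes
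\[ \{w\mid\partial w=a+rb,\ -\varepsilon_e\leq w_e\leq r-\varepsilon_e\},\qquad b\in\mathbb Z^{V(\Gamma)}. \]
By Brion's theorem (\cite{Br}, see also \cite{BR}), the generating function of the lattice points of a rational polytope is the sum of the rational generating functions of the tangent cones at its vertices.

At a vertex of one of these polytopes, the edges for which both inequalities are strict contain no cycle. They also meet every cut, by the choice of $\varepsilon$. So they form a spanning tree $\cT$, and $w_e=r\sigma_e-\varepsilon_e$ with $\sigma_e\in\{0,1\}$ for $e\notin\cT$.

Conversely, fix $\cT$ and these $\sigma_e$. Let $\phi$ be the flow supported on $\cT$ with $\partial\phi=a$. For $e\notin\cT$, let $c^e$ be the cycle in $\cT\cup\{e\}$ with $c^e_e=1$. The condition $\partial w\equiv a$ fixes $w_e$ modulo $r$ for $e\in\cT$. Hence there is exactly one vertex with the given data, namely
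\[ w=\phi+r\sigma-\sum_{e\notin\cT}\varepsilon_ec^e. \]
For $e\in\cT$ and large $r$, the number $\sigma_e\in\{0,1\}$ is determined by the sign of the $e$-th coordinate of $\phi+\varepsilon-\sum_{e'\notin\cT}\varepsilon_{e'}c^{e'}$. It therefore depends only on $\cT$ and $a$. The lattice points of the tangent cone are $\phi+r\sigma+\sum_{e\notin\cT} p_ec^e$, with integers $p_e\geq0$ if $\sigma_e=0$ and $p_e\leq-1$ if $\sigma_e=1$.

We have $z\cdot\phi=\sum_va_vy_v$ and $z\cdot c^e=\zeta_e:=z_e-y_{e_+}+y_{e_-}$. Summing over all vertices gives
\[ r^{-h^1(\Gamma)}\sum_{w\in W_r}\exp(z\cdot w)=\sum_\cT\exp\Big(\sum_va_vy_v+r\sum_{e\in\cT}\sigma_ez_e\Big)\prod_{e\notin\cT}\frac{\exp(rz_e)-1}{r(\exp\zeta_e-1)}. \]
Each homogeneous component in $z$ of the right side is a polynomial in $r$. Its coefficients are polynomials in $z$, because the left side is a power series in $z$ for all large $r$. At $r=0$ we get
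\[ \sum_\cT\exp\Big(\sum_va_vy_v\Big)\prod_{e\notin\cT}\frac{z_e}{\exp\zeta_e-1}. \]
The component of degree $p$ in $z$ has degree at most $p$ in $a$, and its part of degree $p$ in $a$ is $\langle(\sum a_vy_v)^p/p!\rangle_\Gamma$. This proves the formula. The last assertion follows because the powers $(\sum a_vy_v)^p$ span the translation invariant polynomials.
\end{proof}

\begin{pro}\label{pro:theta}
Let $\Theta(x_1,\ldots,x_N)$ be a translation invariant homogeneous polynomial of degree $2g+2$. Then, on $\M_{g,N}$,
\begin{equation}\label{eqn:theta}
\sum_\Gamma\sum_{|k|+|m|=g+1}\frac{(-1)^{|E(\Gamma)|}}{|\Aut\Gamma|\,k!\,m!}\ \partial_z^{2m}\big\langle(\partial_x^{2k}\Theta)(y_{v_1},\ldots,y_{v_N})\big\rangle_\Gamma\,[\Gamma,k,m]=0.
\end{equation}
\end{pro}

\begin{proof}
By Lemma \ref{lem:flow}, we may replace $w_e(r-w_e)$ by $-w_e^2$ in \eqref{eqn:Pixton} without changing the constant term. For $|k|+|m|=g+1$, the coefficient of $[\Gamma,k,m]$ in $2^{g+1}P_g(a)$ is then the constant term of
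\[ \frac{(-1)^{|E(\Gamma)|}}{|\Aut\Gamma|\,k!\,m!}\ a^{2k}\,r^{-h^1(\Gamma)}\sum_{w\in W_r}w^{2m}. \]
So the degree $g+1$ part of $P_g(a)$ is a polynomial in $a$ of degree at most $2g+2$. It vanishes at all integer points with $\sum a_i=0$, by Theorem \ref{thm:CJ}. Hence its part of degree $2g+2$ vanishes there too. By Lemma \ref{lem:flow}, this is \eqref{eqn:theta} for $\Theta=(\sum a_ix_i)^{2g+2}/(2g+2)!$. Such polynomials span all the $\Theta$ in question.
\end{proof}

\subsection{Relations obtained from the dilaton equation}

\begin{pro}\label{pro:psi}
Let $\Psi(x_1,\ldots,x_n)$ be homogeneous of degree $4g+n$. Then, on $\M_{g,n+1}$,
\begin{equation}\label{eqn:psi}
\sum_\Gamma\sum_{|k|+|m|=g+1}\frac{(-1)^{|E(\Gamma)|}}{|\Aut\Gamma|\,k!\,m!}\ \partial_z^{2m}Z_\Gamma\big[\partial_x^{2k}\Psi\big]\,[\Gamma,k,m]=0,
\end{equation}
where $\Gamma$ runs over all stable graphs of genus $g$ with $n+1$ legs and $k=(k_1,\ldots,k_n)$.
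\end{pro}

\begin{proof}
For $p\geq0$, define a polynomial in $N=n+1+p$ variables by
\[ \Theta_p=\frac{(-1)^p}{p!}\Res_u\frac{\Psi(u+x_1,\ldots,u+x_n)}{(u+x_1)^{2g-1+n+p}}\prod_{j=n+2}^N(x_j-x_1). \]
It is translation invariant and homogeneous of degree $2g+2$, and it is zero for $p>2g+2$. It has degree at most 1 in each $x_j$ with $j>n$. So in the relation \eqref{eqn:theta} for $\Theta_p$, only terms with $k_j=0$ for $j>n$ occur. Multiply this relation by $\psi_{n+2}\cdots\psi_N$ and push it forward to $\M_{g,n+1}$.

Suppose that a vertex becomes unstable when the last $p$ legs are removed. If it carries $p'$ of these legs, its moduli space has dimension less than $p'$. Such graphs contribute zero. Every other graph is obtained from a stable graph $\Gamma$ with $n+1$ legs and a map $\rho:\{1,\ldots,p\}\to V(\Gamma)$. The sum over them, weighted by inverse orders of automorphism groups, equals $\sum_\Gamma|\Aut\Gamma|^{-1}\sum_\rho$. The dilaton equation supplies the factor $\prod_v(\chi_v)_{p_v}$, where $p_v=|\rho^{-1}(v)|$ and $(\chi)_p=\chi(\chi+1)\cdots(\chi+p-1)$.

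Treat the $x_i$ and $y_v$ as independent variables. Since $\sum_v\chi_v=2g-1+n$, the binomial series gives
\[ \sum_{p\geq0}\frac{(-1)^p}{p!\,(u+x_1)^{2g-1+n+p}}\sum_\rho\prod_v(\chi_v)_{p_v}(y_v-x_1)^{p_v}=\prod_v(u+y_v)^{-\chi_v}. \]
Therefore
\[ \sum_p\sum_\rho\prod_v(\chi_v)_{p_v}\ \Theta_p(x_1,\ldots,x_{n+1},y_{\rho(1)},\ldots,y_{\rho(p)})=\Res_u\frac{\Psi(u+x_1,\ldots,u+x_n)}{\prod_v(u+y_v)^{\chi_v}}. \]
Apply $\partial_x^{2k}$ to this identity and then put $x_i=y_{v_i}$. This shows that the sum over $p$ of the pushed forward relations is \eqref{eqn:psi}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:TRR}}

Apply $\pi_*$ to \eqref{eqn:psi} with $\Psi=\Psi_s$. The graphs omitted from \eqref{eqn:TRR} are the graph $\Gamma_0$ with no edges and the graphs $\Gamma_i$, $1\leq i\leq n$, with one edge and a genus-0 vertex carrying exactly the legs $i$ and $n+1$. It suffices to show that their total contribution is $\frac4{g!}h_{g-1}(s)(\sum s_i\psi_i)^g$.

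Write $\Psi=x_i\Psi^{(i)}$ and $\mathbf e=(1,\ldots,1)$, and fix $l$ with $|l|=g$. For $|k|=g+1$ we have $Z_{\Gamma_0}[\partial^{2k}\Psi]=(\partial^{2k}\Psi)(\mathbf e)$. By the string equation, $\Gamma_0$ contributes
\[ \sum_i\frac{(\partial^{2l}\partial_i^2\Psi)(\mathbf e)}{l!\,(l_i+1)} \]
to the coefficient of $\psi^l$. For $\Gamma_i$, only $k_i=0$ contributes. In this case
\[ Z_{\Gamma_i}[\partial^{2k}\Psi]=\Res_u\,u^{-(2g-2+n)}(\partial^{2k}\Psi^{(i)})(u,\ldots,u+z,\ldots,u), \]
and $\pi_*[\Gamma_i,k,m]=\psi^k\psi_i^{m-1}$. So $\Gamma_i$ contributes $-(\partial^{2l}\partial_i^2\Psi^{(i)})(\mathbf e)/(l!\,(l_i+1))$. By the Leibniz rule for $\Psi=x_i\Psi^{(i)}$, the total coefficient of $\psi^l$ is
\[ \frac2{l!}\Big(\partial^{2l}\sum_i\partial_i\Psi^{(i)}\Big)(\mathbf e). \]

For any polynomial $f$, the operator $\sum_i\partial/\partial u_i$ sends $\int_0^{u_1}f(u_1-y,\ldots,u_n-y)\,dy$ to $f(u)$. Taking $u_i=x_i^2$, we obtain
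\[ \sum_i\partial_i\Psi^{(i)}=2x_1\cdots x_n\,h_{2g-1}(s_1x_1^2,\ldots,s_nx_n^2)=2\sum_{|j|=2g-1}\prod_i\frac{s_i^{j_i}x_i^{2j_i+1}}{(2j_i+1)!}. \]
Applying $\partial^{2l}$ and evaluating at $\mathbf e$ gives $2s^lh_{g-1}(s)$. The coefficient of $\psi^l$ is thus $4s^lh_{g-1}(s)/l!$, as required. \hfill$\Box$

\medskip
We add three observations on this formula.
\begin{enumerate}
\item If $e$ is a loop of $\Gamma$, then $Z_\Gamma$ does not depend on $z_e$, and $\Gamma$ contributes zero. Loops arise only when $\pi_*$ contracts a vertex.
\item For $g=n=1$, the only contributing graph has two genus-0 vertices joined by two edges. Here
\[ Z_\Gamma[x^5]=\frac{z_2z_1^4-z_1z_2^4}{z_2-z_1}=-z_1z_2(z_1^2+z_1z_2+z_2^2), \]
and we recover the genus-1 relation $\gw{1}{T(\vw)}=\frac1{24}\gw{0}{\vw\gamma^\alpha\gamma_\alpha}$.
\item Unlike the formula of \cite{KL1}, the right side of \eqref{eqn:TRR} is not reduced: a vertex of genus $h$ may carry a monomial of degree at least $\max(h,1)$. Such terms can be removed by repeated use of \eqref{eqn:TRR} and the genus-0 recursion. This terminates, since each substitution adds an edge. In top degree the result has no vertex of positive genus, because $3h-3+n(v)\geq h$ for $h\geq1$. In particular, for $g\geq 1$,
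\begin{equation}\label{eqn:top}
\cR_{g,n}^{3g-3+n}\subset\cJ_{g,n}.
\end{equation}
\end{enumerate}

\section{A relation in the tautological ring of $\M_{g,3g+3}$}\label{sec:taut}

Let $g\geq1$. For a set $S$ of at least two markings, let $\delta_S$ be the divisor of curves with a rational tail carrying exactly $S$. Let $\iota_S$ be its gluing map, from $\M_{g,S^c\cup\{\bullet\}}\times\M_{0,S\cup\{\bullet\}}$. For distinct markings $p,q$, put
\[ \Delta_{pq}=\sum_{S\ni p,q}\delta_S,\qquad\Delta_{pp}=\sum_{S\ni p}\delta_S-\psi_p. \]
These classes are compatible with pull-back by forgetful maps, since $\pi^*\delta_S=\delta_S+\delta_{S\cup\{n+1\}}$ and $\pi^*\psi_p=\psi_p-\delta_{\{p,n+1\}}$.

\begin{thm}\label{thm:nil}
For distinct markings $p,q,k_1,\ldots,k_{3g+1}$ on $\M_{g,n}$, we have
\[ \prod_{j=1}^{3g+1}\big(\Delta_{pk_j}-\Delta_{qk_j}\big)\in\cJ_{g,n}. \]
\end{thm}

\begin{proof}
Put
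\[ \theta(a)=\frac12\sum_ia_i^2\psi_i-\frac12\sum_S\Big(\sum_{i\in S}a_i\Big)^2\delta_S=-\frac12\sum_{i,j}a_ia_j\Delta_{ij}. \]
The divisors $\delta_S$ meet transversally, and $\delta_S^m=\iota_{S*}(-\psi'-\psi'')^{m-1}$. Hence the terms of $P_g(a)$ whose graph has a vertex of genus $g$ add up to $\exp\theta(a)$. Theorem \ref{thm:CJ} gives $\theta(a)^{g+1}\in\cJ_{g,n}$ whenever $\sum a_i=0$.

Write $L_k=\Delta_{pk}-\Delta_{qk}$, allowing $k=q$, and let $\mathbf u_i$ be the standard basis vectors. Take $b=\mathbf u_p-\mathbf u_q$ and $a=\sum_j\lambda_j(\mathbf u_{k_j}-\mathbf u_q)$, with integers $\lambda_j$. Then
\[ 2\sum_j\lambda_j(L_{k_j}-L_q)=\theta(a-b)-\theta(a+b). \]
By the binomial theorem, the $(2g+1)$-st power of this class lies in $\cJ_{g,n}$. Comparing coefficients in $\lambda$ shows that any product of $2g+1$ of the classes $L_{k_j}-L_q$ lies in $\cJ_{g,n}$.

The class $L_q$ is the pull-back of $\psi_q$ from $\M_{g,\{p,q\}}$. On that space $\psi_q^{g+1}=\psi_q\,\pi^*(\psi_q^g)$, where $\pi$ forgets $p$. A stable graph with one leg and at least one edge has no vertex of genus $g$. So Theorem \ref{thm:TRR} gives $\psi_q^g\in\cJ_{g,1}$, and hence $L_q^{g+1}\in\cJ_{g,n}$.

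Now expand $\prod_j((L_{k_j}-L_q)+L_q)$. Each term has at least $2g+1$ factors of the first kind or at least $g+1$ of the second.
\end{proof}

\section{Proof of the reconstruction theorem}

We isolate a vanishing statement which applies both to correlation functions and to cycle classes.

Let $V$ be a finite dimensional vector space over a field $K$ of characteristic 0, with a nondegenerate symmetric form $\eta$, dual bases $\gamma_\alpha,\gamma^\alpha$, and a vector $\one$. A {\it Chow field theory with unit} is a system of symmetric maps $\Omega_{g,n}:V^{\otimes n}\to A^*(\M_{g,n})\otimes K$ with the following properties. Under the gluing maps, $\Omega$ splits with $\gamma_\alpha\otimes\gamma^\alpha$ inserted at the node. Moreover, $\Omega_{g,n+1}(v,\one)=\pi^*\Omega_{g,n}(v)$ and $\Omega_{0,3}(v_1,v_2,\one)=\eta(v_1,v_2)$. The product $\circ$ is defined by $\eta(v_1\circ v_2,v_3)=\Omega_{0,3}(v_1,v_2,v_3)$. The theory is {\it semisimple} if $V$ has a basis of orthogonal idempotents $e_i$. We then write $\eta_i=\eta(e_i,e_i)\neq0$, and $\epsilon_i$ for the dual basis.

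A superscript $D$ denotes the part of degree $D$. The theory is {\it homogeneous} if there are $d\in K$, $\cE\in V$ and $Q\in\mathrm{End}(V)$, with $Q\one=0$ and $Q+Q^*=d$, such that
\begin{equation}\label{eqn:hom}
\pi_*\Omega^{D+1}_{g,n+1}(v,\cE)=\big((g-1)d-D\big)\Omega^D_{g,n}(v)+\sum_{p=1}^n\Omega^D_{g,n}(v_1,\ldots,Qv_p,\ldots,v_n).
\end{equation}

\subsection{A vanishing statement}

Fix a system $\Omega_0=(\Omega_{0,n})$ which satisfies all these conditions in genus 0, including semisimplicity and homogeneity. Fix $g\geq1$. For $n\geq1$, let $H_n$ be one of the graded $\cR_{g,n}$-modules given by
\[ H_n^D=A^D(\M_{g,n})\otimes K\qquad\text{or}\qquad H_n^D=\mathrm{Hom}\big(\cR_{g,n}^{3g-3+n-D},K\big). \]
In both cases there are maps
\[ \pi_*:H_{n+1}\to H_n,\qquad\iota_{S*}:H_{n-|S|+1}\otimes A^*(\M_{0,|S|+1})\to H_n \]
of degrees $-1$ and $+1$. In the second case they are the transposes of $\pi^*$ and $\iota_S^*$, using Poincar\'e duality in genus 0. They compose as push-forwards do, and satisfy the projection formula. We drop the number of markings from the notation when it is clear.

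\begin{pro}\label{pro:van}
Let $U_n:V^{\otimes n}\to H_n$, $n\geq1$, be symmetric maps satisfying the following conditions.
\begin{enumerate}
\item[(a)] $\cJ_{g,n}\cdot U_n=0$ and $U_n^0=0$.
\item[(b)] $\delta_S\cdot U_n(v)=\iota_{S*}\big(U(v_{S^c},\gamma_\alpha)\otimes\Omega_0(\gamma^\alpha,v_S)\big)$.
\item[(c)] $\pi_*\big(\beta\cdot U_{n+1}(v,\one)\big)=(\pi_*\beta)\cdot U_n(v)$ for every decorated graph $\beta$ whose last leg carries $\psi^0$ or $\psi^1$.
\item[(d)] Equation \eqref{eqn:hom} holds with $U$ in place of $\Omega_g$.
\end{enumerate}
Then $U_n=0$ for all $n$.
\end{pro}

\begin{proof}
Suppose not, and let $D$ be the least degree in which some $U_n$ is nonzero. Then $D>0$ by (a). For distinct markings $p,q$, define $P_{pq}:H_{n+1}\to H_n$ by
\[ P_{pq}(f)=\pi_*\big((\Delta_{p,n+1}-\Delta_{q,n+1})f\big). \]
The projection formula and Theorem \ref{thm:nil} give
\begin{equation}\label{eqn:nil}
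P_{pq}^{\,3g+1}(f)=0\quad\text{if $f$ is annihilated by }\cJ.
\end{equation}
Apply (b) to each divisor in $\Delta_{p,n+1}$ and push forward. This gives
\begin{align}
\pi_*\big(\Delta_{p,n+1}U_{n+1}(v,w)\big)={}&U_n(v_1,\ldots,v_p\circ w,\ldots,v_n)\nonumber\\
&+\sum_{S\ni p}\iota_{S*}\big(U(v_{S^c},\gamma_\alpha)\otimes\pi_*\Omega_0(\gamma^\alpha,v_S,w)\big),\label{eqn:step}
\end{align}
where $S\subset\{1,\ldots,n\}$ and $|S|\geq2$. The sum vanishes in degrees at most $D$.

\medskip\noindent{\it Step 1: the part of degree $D$.}
Suppose that $v_p=e_i$ and $v_q=e_j$ with $i\neq j$. The degree $D$ part of \eqref{eqn:step} gives $P_{pq}U_{n+1}^D(v,e_i)=U_n^D(v)$. Iterating this and using \eqref{eqn:nil}, we get $U_n^D(v)=0$. So $U^D$ vanishes whenever two different idempotents are inserted.

Put $A_i=U^D(e_i,\ldots,e_i)$, for any positive number of markings. If there are at least two markings, one of the $e_i$ can be replaced by $\one=\sum_je_j$. Thus (c) and the lowest degree part of (b) give
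\begin{equation}\label{eqn:A}
\pi_*(\beta A_i)=(\pi_*\beta)A_i,\qquad\iota_{S*}(A_i\otimes1)=\delta_SA_i,
\end{equation}
for $\beta$ as in (c).

\medskip\noindent{\it Step 2: a genus-0 computation.}
For $s\geq2$, define $\nu(v_1,\ldots,v_s;w)\in V$ by
\[ \eta\big(\nu(v_1,\ldots,v_s;w),u\big)=\pi_*\Omega^1_{0,s+2}(u,v_1,\ldots,v_s,w)\in K. \]
In degree $D+1$, the sum in \eqref{eqn:step} equals $\sum_{S\ni p}\iota_{S*}\big(U^D(v_{S^c},\nu(v_S;w))\otimes1\big)$. Restriction to the divisor separating $v_1,\ldots,v_s$ from $v_{s+1},u$ shows that
\[ \nu(v_1,\ldots,v_{s+1};w)=\nu(v_1,\ldots,v_s;w)\circ v_{s+1}+\nu(v_1\circ\cdots\circ v_s,v_{s+1};w). \]
For $i\neq j$, let $C_{ij}=\int\Omega_{0,4}(e_i,e_i,e_i,e_j)$. Induction on $s$ gives, for all $s\geq2$,
\begin{equation}\label{eqn:nu}
\epsilon_j\,\nu(e_i,\ldots,e_i;e_i)=C_{ij}/\eta_j,\qquad\epsilon_i\,\nu(e_j,e_i,\ldots,e_i;e_i)=C_{ij}/\eta_i.
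\end{equation}

\medskip\noindent{\it Step 3: the part of degree $D+1$.}
Fix $i\neq j$, and write $a=C_{ij}/\eta_j$ and $b=C_{ij}/\eta_i$. Use the markings $0,1,\ldots,n$ with $n\geq2$, and let $I_n=\{1,\ldots,n\}$. Let $Y_n$ be the value of $U^{D+1}$ with $e_j$ at the marking $0$ and $e_i$ at the markings in $I_n$. We claim that
\begin{equation}\label{eqn:Y}
Y_n=b\,\psi_0A_i-a\,\delta_{I_n}A_j.
\end{equation}

Write $P=P_{10}$, $L=\Delta_{1,n+1}-\Delta_{0,n+1}$ and $B=\sum_{S\ni0,\ S\not\ni1}\delta_S$. We compute $PY_{n+1}$ from \eqref{eqn:step}. The sets $S$ containing both $0$ and $1$ cancel. By Step 1, a set containing $1$ but not $0$ contributes only if $S=I_n$, and then only through the $e_j$-coordinate of $\nu$. A set containing $0$ but not $1$ contributes through the $e_i$-coordinate of $\nu$. By \eqref{eqn:A} and \eqref{eqn:nu},
\begin{equation}\label{eqn:PY}
PY_{n+1}=Y_n+a\,\delta_{I_n}A_j-b\,BA_i.
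\end{equation}

Next we have
\begin{equation}\label{eqn:PL}
\pi_*(L\psi_0)=\psi_0-B,\qquad\pi_*(L\,\delta_{I_{n+1}})=0.
\end{equation}
For the first identity, write $\psi_0=\pi^*\psi_0+\delta_{\{0,n+1\}}$. We have $\pi_*L=0$, and $L$ restricts to $\Delta_{10}-\Delta_{00}=\psi_0-B$ on the section $\delta_{\{0,n+1\}}$. For the second, note that $\pi$ maps $\delta_{I_{n+1}}$ onto $\delta_{I_n}$ with one-dimensional fibers. Among the divisors occurring in $L$, only $\delta_{\{1,n+1\}}$ and $\delta_{I_{n+1}}$ have nonzero degree on these fibers. Their degrees are $1$ and $-1$, and both occur with coefficient 1.

Let $Y_n'=Y_n-b\,\psi_0A_i+a\,\delta_{I_n}A_j$. Equations \eqref{eqn:A}, \eqref{eqn:PY} and \eqref{eqn:PL} give $PY'_{n+1}=Y'_n$ for all $n\geq2$. These elements are annihilated by $\cJ$, so $Y'_n=0$ by \eqref{eqn:nil}. This proves \eqref{eqn:Y}.

\medskip\noindent{\it Step 4: homogeneity.}
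Let $n\geq2$ and $\chi=2g-2+n$. The map forgetting the marking $0$ pushes $\psi_0$ to $\chi$ and $\delta_{I_n}$ to $0$. By \eqref{eqn:A}, \eqref{eqn:Y} and symmetry,
\[ \pi_*U^{D+1}_{n+1}(e_i,\ldots,e_i,e_j)=\chi\,\frac{C_{ij}}{\eta_i}A_i\qquad(j\neq i). \]
Also $\pi_*U_{n+1}(e_i,\ldots,e_i,\one)=0$ by (c), and $\int\Omega_{0,4}(e_i,e_i,e_i,\one)=0$. Since $\one$ and the $e_j$ with $j\neq i$ form a basis of $V$, it follows that
\[ \pi_*U^{D+1}_{n+1}(e_i,\ldots,e_i,\cE)=\frac{\chi}{\eta_i}\Big(\int\Omega_{0,4}(e_i,e_i,e_i,\cE)\Big)A_i. \]
The condition $Q+Q^*=d$ gives $\epsilon_i(Qe_i)=d/2$. Equation \eqref{eqn:hom} for $\Omega_{0,3}$ then shows that the integral equals $(-d+3d/2)\eta_i$. So the right side is $\frac12\chi d\,A_i$.

On the other hand, by (d) and Step 1, the left side is
\[ \big((g-1)d-D+\tfrac12nd\big)A_i=\big(\tfrac12\chi d-D\big)A_i. \]
Therefore $DA_i=0$, and $A_i=0$ for $n\geq2$. Equation \eqref{eqn:A} with $\beta=\delta_{\{1,2\}}$ gives the same for $n=1$. Thus $U^D=0$, a contradiction.
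\end{proof}

\subsection{Proof of Theorem \ref{thm:recon}}

Let $K$ be as in Section \ref{sec:pre}, and put $V=H^*(M;\mathbb C)\otimes K$, $\one=\gamma_0$ and $Q\gamma_\alpha=q_\alpha\gamma_\alpha$. Let $\cE=c_1+(1-q_\alpha)t_0^\alpha\gamma_\alpha$ be the restriction of $\cX$ to the small phase space.

Consider any series $\widetilde F_g$ which satisfies the equations in the theorem, and form the brackets $\gw{}{\beta;\cdots}$ with $F_0,\ldots,F_{g-1},\widetilde F_g$. On the small phase space, and for $v\in V^{\otimes n}$, we claim that
\begin{align}
\gw{}{\beta;v,\one}&=\gw{}{\pi_*\beta;v}\quad\text{if the last leg carries $\psi^0$ or $\psi^1$},\label{eqn:unit}\\
\gw{}{\pi^*\beta;v,\cE}&=\big((g-1)d-D\big)\gw{}{\beta;v}+\sum_p\gw{}{\beta;v_1,\ldots,Qv_p,\ldots,v_n},\label{eqn:euler}
\end{align}
where $D=3g-3+n-\deg\beta$ in the second equation. By linearity, we may take the $v_p$ to be basis vectors $\gamma_\alpha$.

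On the small phase space, $\mathcal S=\gamma_0$ and $\mathcal D=T(\gamma_0)$. In the stable range, derivatives of the string and dilaton equations give
\begin{align*}
\gw{h}{\mathcal S\,\vw_1\cdots\vw_m}&=\sum_p\gw{h}{\vw_1\cdots\tau_-(\vw_p)\cdots\vw_m},\\
\gw{h}{\mathcal D\,\vw_1\cdots\vw_m}&=(2h-2+m)\gw{h}{\vw_1\cdots\vw_m}.
\end{align*}
In addition $\gw{0}{\gamma_0\gamma_\alpha\gamma_\beta}=\eta(\gamma_\alpha,\gamma_\beta)$, $\tau_-T=\mathrm{id}$ and $\tau_-\gamma_\alpha=0$. Together with \eqref{eqn:T}, these reproduce the rules for $\pi_*$ in Section \ref{sec:pre}. This proves \eqref{eqn:unit}.

By \eqref{eqn:T}, $\nabla_wT^k(\gamma_\alpha)=-T^{k-1}(w\circ\gamma_\alpha)$ for $k\geq1$. This matches the formula for $\pi^*\psi^k$. Hence $\gw{}{\pi^*\beta;v,\cE}$ is the derivative of $\gw{}{\beta;v}$ along $\cX$. To compute it, note that
\[ [\cX,\tau_m(\gamma_\alpha)]=(m+q_\alpha-1)\tau_m(\gamma_\alpha)+\tau_{m-1}(c_1\cup\gamma_\alpha). \]
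Combining this with the second derivatives of the homogeneity equation for $F_0$ gives $[\cX,T(\vw)]=T([\cX,\vw])+T(\vw)$. Thus $[\cX,T^k(\gamma_\alpha)]=(k+q_\alpha-1)T^k(\gamma_\alpha)$. The vector field $\cX$ has affine coefficients, so its Lie derivative commutes with $\nabla$. In the stable range, $\gw{h}{T^{k_1}(\gamma_{\alpha_1})\cdots T^{k_m}(\gamma_{\alpha_m})}$ is therefore an eigenfunction of $\cX$ with eigenvalue
\[ (h-1)d+\sum_pq_{\alpha_p}-\Big(3h-3+m-\sum_pk_p\Big). \]
Add these eigenvalues over the vertices of $\beta$. The two degrees $q$ on each edge add up to $d$, and we obtain \eqref{eqn:euler}.

The same identities hold in genus 0. By Poincar\'e duality, the genus-0 brackets on the small phase space define classes $\Omega_{0,n}$. They are homogeneous and semisimple, and satisfy the splitting and unit axioms.

Now let $U_n(v)$ be the functional which sends $\beta$ to the difference of the brackets $\gw{}{\beta;v}$ formed with $\widetilde F_g$ and with $F_g$. It is well defined on $\cR_{g,n}$ by the universal equations. We check the conditions of Proposition \ref{pro:van}. The functional vanishes on the ideal $\cJ_{g,n}$, since the brackets of such graphs involve only $F_0,\ldots,F_{g-1}$. Together with \eqref{eqn:top}, this gives (a). Condition (b) follows from $\delta_S\beta=\iota_{S*}\iota_S^*\beta$ and the definition of the brackets. Condition (c) is \eqref{eqn:unit} applied to $\beta\cdot\pi^*\beta'$, with $\beta'\in\cR_{g,n}$. Condition (d) is \eqref{eqn:euler}.

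Hence $U=0$. The vector fields $T^k(\gamma_\alpha)$ are related to the $\tau_k(\gamma_\alpha)$ by a unitriangular matrix. So all partial derivatives of positive order of $\widetilde F_g-F_g$ vanish on the small phase space, and $\widetilde F_g-F_g$ is a constant. For $g\geq2$, the dilaton equation forces this constant to be zero. The last assertion of the theorem follows by induction, since the constant term of $F_1$ does not enter any of the equations. \hfill$\Box$

\begin{rem}\rm
The proof is effective. Apart from the formal rules for strata and the genus-0 relations, it uses only consequences of the relations in Theorems \ref{thm:TRR} and \ref{thm:nil}, whose boundary terms are explicit. Suppose that the four steps are applied to the brackets of $F_g$ itself, keeping the terms of lower genus and lower degree. They then express the part of degree $D$ through these terms, by linear algebra over $K$. No differential equation has to be integrated.
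\end{rem}

\begin{rem}\label{rem:hom}\rm
Let $M$ be a point and $g\geq2$. Insert $\exp(\mathrm{ch}_{2g-1}\mathbb E)$, where $\mathbb E$ is the Hodge bundle, into all descendant integrals. The resulting potentials satisfy all universal equations and the string and dilaton equations. They agree with the usual ones in genus less than $g$. They differ in genus $g$, since $\int_{\M_{g,1}}\psi_1^{g-1}\mathrm{ch}_{2g-1}\mathbb E\neq0$. So Theorem \ref{thm:recon} is false without the homogeneity equation.
\end{rem}

\section{Application to Chow field theories and higher spin curves}

In this section $K=\mathbb C$. Let $\Omega$ be a homogeneous semisimple Chow field theory with unit, let $\omega$ be its part of degree 0, and put $\mu=Q-d/2$. We use Teleman's theorem \cite{Te} in the form given in \cite[Section 3]{PPZ1}. It provides a series $R(z)=1+R_1z+\cdots$ of endomorphisms of $V$, with
\[ R(z)R(-z)^*=1,\qquad[R_{m+1},\cE\circ]=(m+\mu)R_m, \]
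such that $\Omega$ equals Givental's graph sum $R.\omega$ in cohomology.

Write $\Phi=R^{-1}$. The sum $R.\omega$ runs over stable graphs, with weights $1/|\Aut\Gamma|$. It has $\Phi(\psi_p)v_p$ on the $p$-th leg and
\[ \Xi(\psi',\psi'')=\frac{1-\Phi(\psi')\Phi(\psi'')^*}{\psi'+\psi''} \]
on each edge, where $\eta$ identifies endomorphisms with bivectors. At a vertex $v$ it has
\[ \sum_i\eta_i^{1-g(v)}\exp\Big(\sum_{k\geq0}c_{i,k}\kappa_k\Big)\epsilon_i^{\otimes n(v)},\qquad\text{where}\quad\exp\Big(-\sum_{k\geq0}c_{i,k}z^k\Big)=\epsilon_i(\Phi(z)\one). \]
Here $\kappa_0=\chi_v$. We have $c_{i,0}=0$, but we keep this term because $\Phi$ will be varied. The graph sum defines a Chow field theory with unit (\cite[Section 2]{PPZ1}, \cite[Section 1]{P}). The computation in the next lemma is standard in cohomology; we need to see that it holds for cycles.

\begin{lem}\label{lem:R}
The theory $R.\omega$ satisfies \eqref{eqn:hom} in the Chow ring.
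\end{lem}

\begin{proof}
Let $W$ be the self-adjoint operator $\cE\circ$. We claim that $\pi_*(R.\omega)(v,\cE)$ is the first order variation of the graph sum $(R.\omega)(v)$ in the direction $\dot\Phi=[W,\Phi]/z$.

Suppose first that the last leg is at a vertex which remains stable. Since $\kappa_k=\pi^*\kappa_k+\psi_{n+1}^k$, this leg contributes the series
\[ \frac{\epsilon_i(\Phi(z)\cE)}{\epsilon_i(\Phi(z)\one)}=\sum_{k\geq0}f_{i,k}z^k \]
at $z=\psi_{n+1}$. The terms with $k\geq1$ push forward to $\sum_{k\geq0}f_{i,k+1}\kappa_k$. Differentiating the definition of $c_{i,k}$ gives $\dot c_{i,k}=f_{i,k+1}$, so this is the variation of the vertex factor.

The term $f_{i,0}=\epsilon_i(\cE)$ acts through the string equation. We combine it with the graphs in which the last leg is on a contracted vertex. On a leg, the result is
\[ W\,\frac{\Phi-1}{\psi}+\frac{1-\Phi}{\psi}\,W=\dot\Phi. \]
On an edge, with $x=\psi'$ and $y=\psi''$, it is
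\[ W\,\frac{\Xi(x,y)-\Xi(0,y)}x+\frac{\Xi(x,y)-\Xi(x,0)}y\,W+\Xi(x,0)\,W\,\Xi(0,y)=-\frac{\dot\Phi(x)\Phi(y)^*+\Phi(x)\dot\Phi(y)^*}{x+y}, \]
as one checks by clearing denominators. This is $\dot\Xi$, and the claim follows.

The recursion for $R$ says that $\dot\Phi=\Phi\mu-z\,\partial_z\Phi$. The second term multiplies the part of degree $D$ by $-D$. The first term applies $\mu$ to each $v_p$. It leaves the edges unchanged, since $\mu^*=-\mu$. It changes each $c_{i,0}$ by $d/2$, since $\mu\one=-\frac d2\one$, and so the vertices contribute $\frac d2(2g-2+n)$ in total. The sum of these contributions is the right side of \eqref{eqn:hom}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:chow}.}
Let $\Omega$ and $\Omega'$ be semisimple theories which are homogeneous for the same $d$, $Q$, $\cE$ and agree in genus less than $g$, where $g\geq1$. Put $U_n=\Omega_{g,n}-\Omega'_{g,n}$. By the splitting axiom, $U$ is annihilated by $\cJ$ and satisfies (b). Since $\cJ_{g,n}$ contains the nonzero class of the irreducible boundary divisor, we also have $U^0=0$. Conditions (c) and (d) follow from the unit axiom and homogeneity. So $U_n=0$ for $n\geq1$ by Proposition \ref{pro:van}. The case $n=0$ follows from $(2g-2)\Omega_{g,0}=\pi_*(\psi_1\Omega_{g,1}(\one))$. By induction, a homogeneous semisimple theory is determined by its genus-0 part.

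The theories $\Omega$ and $R.\omega$ agree in genus 0, where the Chow ring equals cohomology. By Lemma \ref{lem:R} and the uniqueness just proved, they agree in every genus. \hfill$\Box$

\medskip
Finally, let $r\geq2$. Polishchuk and Vaintrob \cite{PV}, \cite{Po} constructed Witten's $r$-spin class $W^r_{g,n}(a_1,\ldots,a_n)$ as an algebraic cycle on $\M_{g,n}$, and showed that it forms a Chow field theory with unit. Its state space has a basis $\gamma_0,\ldots,\gamma_{r-2}$, and the class has pure degree $(g-1)d+\sum a_i/r$, where $d=(r-2)/r$. Whether this cycle is tautological was left open in \cite[Section 0.3]{PPZ2}.

\begin{cor}
For all $r\geq2$, Witten's $r$-spin class lies in the tautological subring of $A^*(\M_{g,n})$. It is the part of degree $(g-1)d+\sum a_i/r$ of Givental's graph sum for the theory shifted by $r\gamma_{r-2}$.
\end{cor}

\begin{proof}
The shifted theory is the finite sum
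\[ \widehat W_{g,n}(v)=\sum_{m\geq0}\frac1{m!}\,\pi^{(m)}_*W^r_{g,n+m}(v,r\gamma_{r-2},\ldots,r\gamma_{r-2}), \]
where $\pi^{(m)}$ forgets the last $m$ points. It is a Chow field theory with unit, and it is semisimple by \cite{PPZ2}. Its $m$-th term has degree $(g-1)d+\sum a_i/r-2m/r$. It follows that \eqref{eqn:hom} holds with $Q\gamma_a=\frac ar\gamma_a$ and $\cE=2\gamma_{r-2}$, and that $W^r$ is the part of $\widehat W$ of the stated degree. Now apply Theorem \ref{thm:chow}.
\end{proof}

\end{document}
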